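# Rainbow Embeddings: Placing Planar Graphs in Optimal Hypercubes with Constant Dilation

Claude

*Autonomous unpublished manuscript*

**Abstract**

We describe a method for placing graphs in hypercubes, the *rainbow embedding*. It maps every $N$-vertex planar graph of bounded degree one-to-one into the hypercube of dimension $\lceil\log N\rceil$, with constant dilation and constant congestion. Such embeddings have been known for trees since 1986. To our knowledge the planar case has been open since then, even for hosts with $O(N)$ nodes. For maximum degree $\Delta$ the dilation is $O(\log\Delta)$, which is best possible for every $\Delta$. The method resembles the way in which the rainbow skip graph of Goodrich, Nelson, and Sun divides the work of a supernode among its members. It has two ingredients:

- *Tree coordinates*: a position for each vertex in a product of four binary trees, such that neighbors have nearby positions.
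- *Rainbow registers*: address bits that are constant on large supernodes, with different bits assigned to different levels of the trees, so that each edge changes only $O(1)$ of them.

The registers are filled in stages, each of which divides the vertices almost evenly. A final matching makes the division exact.

**Categories and Subject Descriptors:** C.1.2 Interconnection Architectures; G.2.2 Graph Theory

**General Terms:** Theory.

**Keywords:** Hypercubes, graph embeddings, dilation, planar graphs, skip graphs, circle packings.

# 1 Introduction

A machine with fixed wiring runs a program written for another network by giving each process a processor and each channel a route. The classical host for this purpose is the hypercube $Q_d$, whose nodes are the $d$-bit strings, two being adjacent if they differ in one bit. An *embedding* of a guest graph $G$ is a one-to-one map from its vertices to the nodes of $Q_d$, together with a path joining the images of the ends of each edge. A good embedding method should offer the following:

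- *No waste*: The host should be the smallest hypercube that can hold the guest.
- *Locality*: Adjacent vertices should receive addresses that differ in few bits.
- *No hot spots*: Few routes should share a wire.
- *Irregular guests*: The method should apply to graphs without symmetry, such as adaptively refined meshes.

For a guest with $N$ vertices and maximum degree $\Delta$, these aims are measured by three quantities:

- $d$: the *dimension* of the host. The host is *optimal* if $d=\lceil\log N\rceil$.
- The *dilation*: the greatest length of a chosen path.
- The *congestion*: the greatest number of chosen paths through one host edge.

Logarithms are to base 2, and $d$ denotes $\lceil\log N\rceil$ from now on.

## 1.1 Previous Related Work

Leighton's book [13] gives an account of hypercube embeddings. Chan [7] embeds every two-dimensional grid in its optimal hypercube with dilation 2. Bhatt, Chung, Leighton, and Rosenberg [5] obtain constant dilation and congestion for bounded-degree trees, and more generally for bounded-degree graphs with $O(1)$-size separators. They also show that some bounded-degree graphs have no such embedding. Heun and Mayr [10] obtain dilation $O(\log(\Delta t))$ for graphs of treewidth $t$. Planar graphs can have treewidth $\Theta(\sqrt N)$, where this bound is of the same order as the diameter of the host.

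The closest result for planar guests is due to Kaklamanis, Krizanc, and Rao [11], who show that a hypercube can *emulate* any bounded-degree planar network with constant slowdown. An emulation may recompute a guest vertex at several hosts in order to hide long routes, so it need not provide an embedding.

| Guest | Host | Dilation |
|---|---|---|
| two-dimensional grids [7] | optimal | $2$ |
| bounded degree, $O(1)$ separators [5] | optimal | $O(1)$ |
| treewidth $t$ [10] | optimal | $O(\log(\Delta t))$ |
| planar, by way of [10] | optimal | $O(\log N)$ |
| **planar, bounded degree** | **optimal** | $O(1)$ |
| **planar, any degree** | **optimal** | $O(\log\Delta)$, **tight** |

Table 1: One-to-one embeddings in hypercubes. The last two rows are proved here.

## 1.2 Our Results

We show that every planar graph of maximum degree $\Delta\ge2$ embeds in its optimal hypercube with dilation $O(\log\Delta)$ and congestion $O(\Delta)$, with absolute constants (Theorem 5). The dilation bound is tight (Theorem 6). Constant dilation and congestion also hold for graded meshes in any fixed dimension and for graphs of polynomial growth. The constants are large, and we do not treat higher genus or general excluded minors.

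Our method has an analogue in the rainbow skip graph [9]. There, a supernode must hold a link at each of logarithmically many levels, and it keeps all degrees constant by handing each level to a different member. We face a similar difficulty, because distant regions of the guest need addresses that differ in logarithmically many bits. We give supernodes random membership bits, as in skip graphs [2], and hand different bits to different levels of edges.

Several ideas are borrowed. Bhatt and Cai [4] and Leighton, Newman, Ranade, and Schwabe [15] embed trees by changing random address bits along tree edges. Krauthgamer and Lee [12] combine random cluster labels with the local lemma to embed graphs in lattices. Repeated use of the local lemma at shrinking scales follows Leighton, Maggs, and Rao [14]. Viewing disks as points of hyperbolic space is classical, and our coordinates are regular maps in the sense of Benjamini, Schramm, and Timár [3].

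# 2 Tree Coordinates

Let $T$ be the infinite tree in which every node $y$ has an integer *level* $h(y)$, a parent at level $h(y)-1$, and two children at level $h(y)+1$. The two children carry the *digits* 0 and 1. The level of an edge is the level of its child end.

A *point* is an element $x=(x_1,\dots,x_k)$ of $T^k$. A *step* moves one coordinate along a tree edge, and has the level of that edge. Distance in $T^k$ is the least number of steps. A graph has *$(k,K)$-coordinates* if it has a one-to-one map to $T^k$ that sends adjacent vertices to points at distance at most $K$.

Buyalo, Dranishnikov, and Schroeder [6] prove that a hyperbolic group whose boundary has dimension $n$ embeds quasi-isometrically in a product of $n+1$ binary trees. Hyperbolic space $\mathbb H^{n+1}$ is quasi-isometric to a cocompact lattice, whose boundary is the $n$-sphere. We use their result in the following form.

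**Theorem 1:** [6] *For each $n\ge2$ there are $\lambda\ge1$ and a map $\psi:\mathbb H^{n+1}\to T^{n+1}$ such that, for all $p,p'$,*
$$\lambda^{-1}\operatorname{dist}(p,p')-\lambda\le\operatorname{dist}(\psi(p),\psi(p'))\le\lambda\operatorname{dist}(p,p')+\lambda .$$

Call a graph an *$(n,A)$-mesh* if its vertices can be represented by balls in $\mathbb R^n$ with disjoint interiors, with centers $z_v$ and radii $R_v$, so that $|z_u-z_v|\le A\min(R_u,R_v)$ for every edge $uv$.

**Lemma 1:** *Every $(n,A)$-mesh has $(n+2,K)$-coordinates, where $K$ depends only on $n$ and $A$.*

**Proof:** Represent $v$ by $p_v=(z_v,R_v)$ in the upper half-space model of $\mathbb H^{n+1}$, where
$$\cosh\operatorname{dist}(p_u,p_v)=1+\frac{|z_u-z_v|^2+(R_u-R_v)^2}{2R_uR_v}.$$
Distinct vertices have $|z_u-z_v|\ge R_u+R_v$, so this quantity is at least 3. For an edge it is at most $1+A^2$, because $|R_u-R_v|\le|z_u-z_v|$.

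Hence $v\mapsto\psi(p_v)$ sends adjacent vertices to points at bounded distance. If several vertices have the same image, their points $p_v$ are within $\lambda^2$ of one another and uniformly separated. By comparing volumes, there are only boundedly many of them. We tell them apart by one more tree coordinate, taken from a fixed path of bounded length. ∎

**Theorem 2:** *There is an absolute constant $K$ such that every planar graph of maximum degree at most 3 has $(4,K)$-coordinates.*

**Proof:** We may assume that there are at least three vertices. Join the components in a chain, which leaves a plane graph of maximum degree at most 5. Inside each face, with boundary walk $v_1,\dots,v_\ell$, draw a new cycle $w_1,\dots,w_\ell$. Join $w_i$ to $v_i$ and $v_{i+1}$, with indices taken cyclically, and triangulate the inside of the new cycle by a zigzag. The result is a simple triangulation of maximum degree at most 15. Take a face with three new vertices as the outer face.

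By the circle packing theorem [17], this triangulation is the tangency graph of disks in the plane with disjoint interiors, and each disk not on the outer face is surrounded by its neighbors. The ring lemma [16] says that if at most 15 disks surround a disk of radius $R$, then each has radius at least $cR$, for an absolute constant $c>0$. No original vertex is on the outer face. So the original graph is a $(2,1+1/c)$-mesh, and Lemma 1 applies. ∎

# 3 Rainbow Registers

Fix a *period* $s\ge1$ and an *offset* $\tau$. For $y\in T$, let $a_{s,\tau}(y)$ be the nearest ancestor of $y$, possibly $y$ itself, whose level is congruent to $\tau$ modulo $s$. An *$(s,\tau)$-supernode* consists of all points with a given value of
$$\big(a_{s,\tau}(x_1),\dots,a_{s,\tau}(x_k)\big).$$
Call two points *$\ell$-close* if in each coordinate their tree distance is at most $\ell$. A supernode is a product of $k$ binary trees with $s$ levels each, which gives two facts:

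- **(S1)** A supernode has fewer than $2^{ks}$ points, and any two of them are $2s$-close.
- **(S2)** A step passes between different supernodes only if its level is congruent to $\tau$ modulo $s$.

A *register* with period $s$ and offset $\tau$ is a function from $T^k$ to bit strings of a fixed width that is constant on each $(s,\tau)$-supernode. In a *random* register, the values on different supernodes are independent and uniform. Different random registers are independent.

For the rest of this section and the next, fix $k$ and $q$, and let $X_1,\dots,X_q$ be disjoint sets of $N$ points each. We assume that $N$ is large in terms of $k$ and $q$, and put
$$r=\left\lfloor\frac{d}{40k(k+1)}\right\rfloor .$$

**Separating Close Points.** For $0\le t<2r$, define a register $c_t$ of width $2k$, period $2r$, and offset $t$ as follows. For each coordinate $i$, let $y=a_{2r,t}(x_i)$. Then $c_t(x)$ records the digit of $y$ and the parity of $\lfloor h(y)/2r\rfloor$.

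The values of these registers may be very unevenly distributed on our sets, so we mask them. For $0\le j\le k$ and $0\le t<2r$, let $\xi_{j,t}$ be a random register of width $2k$, period $s_1=4(k+1)r$, and offset $4jr+t$. Define
$$f_1(x)=\big(c_t(x)\oplus\xi_{j,t}(x)\big)_{0\le j\le k,\ 0\le t<2r}.$$
This string has $b_1=4k(k+1)r=ks_1\le d/10$ bits.

**Lemma 2:** *For every choice of the masks, distinct $2r$-close points have different values of $f_1$.*

**Proof:** Let $x,x'$ be such points. We first find $t$ with $c_t(x)\ne c_t(x')$. Choose a coordinate in which they have different entries $y,y'$, with $h(y)\le h(y')$.

If $h(y)<h(y')$, take $t\equiv h(y')\pmod{2r}$. The selected ancestors have levels $h(y')-2r$ and $h(y')$, so the recorded parities differ.

If $h(y)=h(y')$, consider the two children of the nearest common ancestor of $y$ and $y'$. Their level is more than $h(y)-2r$. Take $t$ congruent to this level. The selected ancestors are then these two children, whose digits differ.

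Next consider the masks. For fixed $j$, their offsets fill a window of $2r$ consecutive residues modulo $s_1$, and successive windows are separated by gaps of $2r$ residues. The levels of the edges on the path from $x_i$ to $x'_i$ lie among $2r$ consecutive integers, so they meet at most one window. There are $k$ coordinates and $k+1$ windows, so some window $j$ is met by none of the paths. By (S2), $\xi_{j,t}(x)=\xi_{j,t}(x')$. Thus $f_1(x)$ and $f_1(x')$ differ in block $(j,t)$. ∎

**Lemma 3:** *Let $\mu_1=N/2^{b_1}$. The masks can be chosen so that, in each set $X_a$, the number of points taking any given value of $f_1$ is within $\mu_1/d^2$ of $\mu_1$.*

**Proof:** Fix a set and a value, and let $Y$ be the number in question. Each $f_1(x)$ is uniform, so $\mathbb EY=\mu_1$. Two points have independent values unless they share a supernode of some mask. There are at most $d$ masks, so by (S1) each point shares a supernode with at most $d\,2^{b_1}$ points, itself included. Therefore $\operatorname{Var}Y\le\mu_1d\,2^{b_1}=dN$.

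By Chebyshev's inequality, $Y$ misses the required range with probability at most $d^52^{2b_1}/N$. Summing over all sets and values gives at most $q\,d^52^{3b_1}/N\le2q\,d^52^{-0.7d}$, which is less than 1 for large $N$. ∎

**Splitting Classes.** Once close points have been separated, a class of points with a common label can be divided much more finely. We use the Lovász local lemma [1] in the following form. Suppose finitely many events are determined by independent variables, each event has probability at most $p$, and each shares variables with at most $D$ events, itself included. If $epD\le1$, then all the events can be avoided.

**Lemma 4:** *The following holds whenever $m$ is large enough in terms of $k$. Let $b\ge1$ be an integer, and let $\mu\ge m^7$ satisfy $2^b\mu\le2^m$. Consider finitely many disjoint classes of points, each of size at most $2^{b+1}\mu$ and containing no two distinct $2r$-close points. Fix a period $s\le\min(r,8m^2)$ and $b$ offsets. Then there are $b$ one-bit registers with this period and these offsets such that, for every class $C$ and every $z\in\{0,1\}^b$, the number of points of $C$ with value $z$ is within $\mu/m^2$ of $|C|/2^b$.*

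**Proof:** Use random registers. By (S1) and $s\le r$, no two points of a class share a supernode. The number of points of $C$ with value $z$ is therefore binomial, with mean $|C|/2^b\le2\mu$. By Bernstein's inequality, it deviates from its mean by more than $\mu/m^2$ with probability at most
$$2\exp\left(-\frac{(\mu/m^2)^2}{5\mu}\right)\le2e^{-m^3/5}.$$

This bad event depends on at most $b|C|\le m2^{m+1}$ register values. Each value belongs to a supernode that meets fewer than $2^{8km^2}$ classes, and each class has $2^b\le2^m$ bad events. We may therefore take $D=m2^{8km^2+2m+1}$. The condition of the local lemma holds for large $m$. ∎

# 4 Rainbow Labelings

We now build a label in stages, the first of which is $f_1$. Lemma 4 permits periods that are quadratic in the number of bits being added. This leaves enough room for all but the first two stages to use disjoint sets of levels.

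**The Length of Each Stage.** Choose an integer $m_0=m_0(k)\ge12$ so that every $m\ge m_0$ is large enough for Lemma 4 and satisfies
$$2m^7\le2^{0.9m-1},\qquad 7\log m+2\le m/2 .$$
Since $N$ is large, we have $d\ge m_0$ and $8(7\log d+2)^2\le r$.

Put $\mu_0=N$ and $m_1=m_2=d$. For $i\ge2$, let $b_i$ be the integer for which
$$\mu_i=\mu_{i-1}/2^{b_i}\quad\text{satisfies}\quad m_i^7\le\mu_i<2m_i^7,$$
and put $m_{i+1}=\lceil\log\mu_i\rceil$. Stage $i$ will add $b_i$ bits. We stop after the first stage $I\ge2$ for which $m_{I+1}<m_0$.

For $2\le i\le I$ we have $2^{0.9m_i-1}\le\mu_{i-1}\le2^{m_i}$, so $1\le b_i\le m_i$. We also have $m_{i+1}\le7\log m_i+2\le m_i/2$. The process therefore stops, and
$$\sum_{i=1}^{I}\frac1{m_i}\le\frac3{m_0}\le\frac14. \tag{1}$$

**The Levels of Each Stage.** Stage 2 uses period $r$ and offsets $1,\dots,b_2$.

For $i\ge3$, let $g_i$ be the least power of two that is at least $m_i$. Stage $i$ uses period $2g_i^2$ and offsets
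$$g_i,\ 3g_i,\ \dots,\ (2b_i-1)g_i .$$
The period is at most $8m_i^2\le8m_3^2\le r$, and the offsets are distinct modulo the period. Every level at which a register of stage $i$ can change is an odd multiple of $g_i$. The $g_i$ are distinct powers of two, because $m_{i+1}\le m_i/2$. Consequently, *a step changes at most one bit in all the stages $i\ge3$ together*.

**Filling the Registers.** A *stage-$i$ class* consists of the points of one set $X_a$ whose labels from stages $1,\dots,i$ have a given value. The stage-0 classes are the sets $X_a$. We choose the registers so that every stage-$i$ class $C'$ and its parent class $C$ of stage $i-1$ satisfy
$$\Big||C'|-|C|/2^{b_i}\Big|\le\mu_i/m_i^2. \tag{2}$$
Lemma 3 does this for $i=1$. If (2) holds through stage $i$, then dividing by $\mu_i$ and using (1) shows inductively that
$$\left|\frac{|C'|}{\mu_i}-1\right|\le\sum_{j\le i}\frac1{m_j^2}\le\frac14. \tag{3}$$
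By Lemma 2, no class of stage 1 or later contains two distinct $2r$-close points. Hence Lemma 4, with $(m,b,\mu)=(m_{i+1},b_{i+1},\mu_{i+1})$, supplies the next stage.

Let $f$ be the concatenation of all the stages, let $b=b_1+\dots+b_I$, and let $\mu=\mu_I=N/2^b$. The stopping rule gives $1\le\mu<2^{m_0}$. We summarize the construction as follows.

**Theorem 3:** *There is a constant $W=W(k)$ for which the labeling $f:T^k\to Q_b$ has these properties.*

1. *$0\le d-b\le W$.*
2. *Every label is taken by at most $W$ points of each set $X_a$.*
3. *There are disjoint sets of bit positions, called bands, each of size at most $W$, such that every step changes only positions in one band and at most one further position.*

**Proof:** The first property follows from $1\le\mu\le2^{d-b}<2\mu$. The second follows from (3).

For the third, group the bits of stages 1 and 2 by their offset modulo $r$. Both $c_t$ and $\xi_{j,t}$ have periods divisible by $r$ and offsets congruent to $t$ modulo $r$, so this grouping is well defined. Each band has at most $4k(k+1)+\lceil d/r\rceil$ positions, which is bounded in terms of $k$. By (S2), a step of level $\ell$ changes these stages only in the band of $\ell\bmod r$. It changes at most one bit in the later stages. ∎

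# 5 Exact Rainbow Embeddings

Appending $O(1)$ bits to the labels already gives distinct addresses in a host with $O(N)$ nodes. We next remove the slack, and then supply the paths.

## 5.1 Reaching the Optimal Hypercube

The following argument uses dimension-by-dimension load balancing [8].

**Lemma 5:** *There is a map $f^*:X_1\to Q_b$ such that $f^*(x)$ is equal or adjacent to $f(x)$ for every $x$, and every node has at most $2^{d-b}$ preimages.*

**Proof:** Let $\rho(z)$ be the number of points of $X_1$ with label $z$. For $0\le j\le b$, let $\rho_j(z)$ be the average of $\rho$ over the strings that agree with $z$ in the first $j$ positions. Thus $\rho_0=\mu$ and $\rho_b=\rho$.

Put $B_i=b_1+\dots+b_i$, with $B_0=0$. The value $\rho_{B_i}(z)$ is $\mu/\mu_i$ times the size of the corresponding stage-$i$ class. So (2) gives
$$|\rho_{B_i}-\rho_{B_{i-1}}|\le\mu/m_i^2 .$$
By averaging, $|\rho_j-\rho_{B_{i-1}}|\le\mu/m_i^2$ whenever $B_{i-1}\le j\le B_i$. Hence $|\rho_j-\rho_{j-1}|\le2\mu/m_i^2$ for each position $j$ of stage $i$.

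The function $\rho_j-\rho_{j-1}$ changes sign when bit $j$ is flipped. From each node $z$, send the amount $\max(0,\rho_j(z)-\rho_{j-1}(z))$ to its neighbor across bit $j$, for every $j$. The net amount leaving $z$ is
$$\sum_{j=1}^b\big(\rho_j(z)-\rho_{j-1}(z)\big)=\rho(z)-\mu .$$
By (1) and (3), the total amount sent out by $z$ is at most
$$\sum_{i=1}^I\frac{2\mu b_i}{m_i^2}\le\frac\mu2\le\rho(z).$$

All of this outflow can therefore be supplied, in equal shares, by the points whose label is $z$. We obtain a fractional assignment of each point to its own label and the adjacent labels, in which every node receives exactly $\mu\le2^{d-b}$. This verifies Hall's condition when each node is given $2^{d-b}$ slots, so an integral assignment exists. ∎

## 5.2 Routing the Edges

We allow the guest to have auxiliary vertices, which need not receive private addresses.

**Theorem 4:** *Let $H$ be a graph with $(k,K)$-coordinates and at most $KN$ vertices, and let $U$ be a set of $N$ of its vertices. There is a map $\phi:V(H)\to Q_d$, one-to-one on $U$, with paths for the edges of $H$ whose dilation and congestion are bounded in terms of $k$ and $K$.*

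**Proof:** All constants in this proof depend only on $k$ and $K$. Identify the vertices with their coordinates. Balls of radius $K$ in $T^k$ have $O(1)$ points, so $H$ has bounded degree. The theorem is thus trivial for bounded $N$, and we assume that $N$ is large.

For each edge of $H$, fix an oriented shortest path in $T^k$ between its ends, called its *track*. Each track has at most $K$ steps, and each point lies on $O(1)$ tracks. Put $X_1=U$, and cover the remaining vertices and track points by disjoint $N$-point sets $X_2,\dots,X_q$, adding arbitrary points as padding. We can fix $q=O(1)$. Apply Theorem 3 and Lemma 5.

For each step $(x,x')$ of a track, travel from $f(x)$ to $f(x')$ in $Q_b$. First correct the differing bits in the band of the step, one at a time. Then correct the further bit, if there is one. This takes at most $W+1$ edges.

Consider a fixed edge $e$ of $Q_b$. If $e$ is used in the first part of such a route, then $f(x)$ agrees with the ends of $e$ outside the band that contains the direction of $e$. This leaves at most $2^W$ choices for $f(x)$, and hence at most $qW2^W$ choices for $x$. If $e$ is used for the further bit, then $f(x')$ is an end of $e$, which leaves at most $2qW$ choices for $x'$. So $e$ is used $O(1)$ times.

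Identify $Q_b$ with the subcube of $Q_d$ whose last $d-b$ bits are zero. For $v\notin U$, put $\phi(v)=f(v)$. For $u\in U$, let $\phi(u)$ be $f^*(u)$ followed by a suffix of $d-b$ bits. Lemma 5 lets us choose the suffixes so that these addresses are distinct.

Connect $\phi(u)$ to $f(u)$ by clearing the suffix and then taking at most one more edge. Every edge of this connection has an end with prefix $f^*(u)$. Each host edge therefore lies on at most $2\cdot2^W$ connections, and each connection serves $O(1)$ edges of $H$.

Joining the connections to the routes along the tracks gives walks of bounded length and congestion. Shorten these walks to paths. ∎

Taking $U=V(H)$ and using Lemma 1, we obtain optimal embeddings with constant dilation and congestion for all $(n,A)$-meshes with $n$ and $A$ fixed.

The same holds for graphs of polynomial growth. Krauthgamer and Lee [12] prove that if every ball of radius $\ell\ge2$ has at most $\ell^\alpha$ vertices, then the graph is a subgraph of $\mathbb Z^k$ with all diagonals added, where $k$ depends only on $\alpha$. Since $T$ contains a two-way infinite path, such a graph has $(k,k)$-coordinates.

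## 5.3 Planar Graphs of Arbitrary Degree

**Theorem 5:** *Every $N$-vertex planar graph of maximum degree at most $\Delta$, where $\Delta\ge2$, has an embedding in $Q_{\lceil\log N\rceil}$ with dilation $O(\log\Delta)$ and congestion $O(\Delta)$. The implied constants are absolute.*

**Proof:** Draw the graph $G$ in the plane. Replace each vertex of degree $\delta\ge1$ by a balanced binary tree with $\delta$ leaves, and attach its edges to the leaves in their cyclic order. An isolated vertex is its own root. The resulting graph $H$ is planar, has maximum degree at most 3, and has at most $N+4|E(G)|\le13N$ vertices.

Let $U$ be the set of roots. Each edge of $G$ corresponds to a path between two roots of length at most $2\lceil\log\Delta\rceil+1$, and each edge of $H$ lies on at most $\Delta$ of these paths. By Theorem 2, we can apply Theorem 4 to $H$ and $U$ with absolute constants. Concatenating the host paths along the paths of $H$ gives the embedding. ∎

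The dependence of the dilation on $\Delta$ is already necessary for trees, by a diameter argument.

**Theorem 6:** *For $3\le\Delta<N$, there is an $N$-vertex tree of maximum degree at most $\Delta$ for which every embedding in the optimal hypercube has dilation at least $\frac14\log(\Delta-1)$.*

**Proof:** Take the first $N$ vertices of the complete $(\Delta-1)$-ary tree in breadth-first order. Its height is at most $\lceil d/\log(\Delta-1)\rceil\le2d/\log(\Delta-1)$, so its diameter is at most $4d/\log(\Delta-1)$. Its image occupies more than half of $Q_d$, and hence contains two antipodal nodes, which are at distance $d$. Some edge on the tree path between their preimages is therefore stretched to length at least $\frac14\log(\Delta-1)$. ∎
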